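# Universal completions of representations of $p$-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be an admissible unitary Banach representation of a $p$-adic reductive group. We give a condition on $\Pi$ modulo $p$ which forces $\Pi$ to be the universal unitary completion of its locally analytic vectors. It holds, for every group, when the reduction is built from principal series, or more generally from inductions of supersingular representations of products of $\mathrm{GL}_2(\mathbf Q_p)$. In the other direction, an irreducible representation of an inner form of $\mathrm{GL}_4$ can have an infinitesimal character while its analytic vectors have no universal completion. Both proofs use a Mahler basis, which exists for every admissible representation of every $p$-adic Lie group and answers a density question of Colmez and Dospinescu.

## Introduction

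### 0.1. Notation

Fix a finite extension $L$ of $\mathbf Q_p$, with integers $\mathcal O$, uniformiser $\varpi$ and residue field $k$, and normalise $v_p(p)=1$. A *reductive group* means the group of $\mathbf Q_p$-points of a connected reductive group over $\mathbf Q_p$. By restriction of scalars, this includes groups over finite extensions. Lie algebras are taken over $\mathbf Q_p$ and written in gothic letters.

Let $\Pi$ be an admissible $L$-Banach representation of a $p$-adic Lie group $G$. Let $H\subset G$ be a uniform open subgroup with minimal generators $h_1,\dots,h_d$. Put $b_i=h_i-1$ and $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. Choose an $H$-invariant valuation $v_\Pi$ on $\Pi$, with values in $v_p(L)$ and unit ball $\Pi_0$. If $\Pi$ is unitary, we take $v_\Pi$ to be $G$-invariant and call $\pi=\Pi_0/\varpi\Pi_0$ the *reduction* of $\Pi$. For $r>0$, set
$$v^{(r)}(x)=\inf_\alpha\big(v_\Pi(b^\alpha x)-r|\alpha|\big),\qquad \Pi_r=\{v^{(r)}>-\infty\},\qquad \Pi_r^0=\{v^{(r)}\ge0\}.$$
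By Amice's theorem, the space $\Pi^{\rm an}$ of locally analytic vectors is the inductive limit of the Banach spaces $\Pi_r$ as $r\to0$ (see [ST2], [CD]).

### 0.2. Unitary completions and locally analytic vectors

Following Emerton [Em1], a unitary $\Pi$ is the *universal completion* of $\Pi^{\rm an}$ if every continuous $G$-map from $\Pi^{\rm an}$ to a unitary Banach representation extends uniquely to $\Pi$. Colmez and Dospinescu [CD] proved this for $\mathrm{GL}_2(\mathbf Q_p)$, when $\Pi$ has a central character and $\pi$ has finite length. They record Emerton's question of whether it persists for other reductive groups. Their proof goes through the $p$-adic local Langlands correspondence.

Call a smooth $k$-representation $\sigma$ of a reductive group $G'$ *elementary* if there is a decomposition $\mathfrak g'=\mathfrak{sl}_2(\mathbf Q_p)^a\oplus\mathfrak l$, with $a\ge0$, for which the following holds. After enlarging $k$ and restricting to an open subgroup, $\sigma$ is a subquotient of a finite sum of representations $\tau_1\boxtimes\dots\boxtimes\tau_a\boxtimes1$, where the $\tau_i$ are absolutely irreducible supersingular representations of $\mathrm{GL}_2(\mathbf Q_p)$. For $a=0$ this means that $\sigma$ is finite-dimensional.

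**Theorem 0.1.** *Let $\Pi$ be an admissible unitary representation of a reductive group $G$. Suppose that $\pi$ has a finite filtration by subquotients of parabolic inductions $\mathrm{Ind}_Q^G\sigma$ with $\sigma$ elementary. Then:*

(i) *For $r$ small, $\sum_{g\in G}g\,\Pi^0_r$ is commensurable with $\Pi_0\cap\Pi^{\rm an}$. In particular, $\Pi_r$ generates $\Pi^{\rm an}$ as an $L[G]$-module.*

(ii) *$\Pi$ is the universal completion of $\Pi^{\rm an}$. Hence $\mathrm{Hom}_G(\Pi,\Pi')=\mathrm{Hom}_G(\Pi^{\rm an},\Pi'^{\rm an})$ for every admissible unitary $\Pi'$.*

(iii) *The centre $Z(\mathfrak g)$ of the enveloping algebra acts on $\Pi^{\rm an}$ through a finite-dimensional quotient, and through a character if $\Pi$ is absolutely irreducible.*

**Corollary 0.2.** *These conclusions hold if $G$ is split over $\mathbf Q_p$, $\pi$ has finite length, and one of the following is true:*

- *$G$ has semisimple rank one;*
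- *$G$ has semisimple rank two (for instance $\mathrm{GL}_3$, $\mathrm{GSp}_4$ or $\mathrm G_2$) and $\pi$ has no supercuspidal constituent.*

**Remark 0.3.** (i) There is no condition on $p$, no infinitesimal character is assumed, and $\Pi$ itself need not be induced. When $\Pi$ is induced from a finite-dimensional representation, (ii) is contained in [BH, Prop. 3.1]. For $\mathrm{GL}_2(\mathbf Q_p)$ we recover the theorem of [CD] using only the classification modulo $p$.

(ii) Theorem 0.1 falls short of a full answer to Emerton's question. It says nothing when $\pi$ involves a supersingular representation of a non-compact simple factor other than $\mathrm{SL}_2(\mathbf Q_p)$.

Some hypothesis is needed, even in the presence of an infinitesimal character.

**Theorem 0.4.** (i) *Let $P$ be a minimal parabolic subgroup of a reductive group $G$, and $\sigma$ an admissible unitary representation of its Levi quotient, with a central character. Let $\Pi$ be the continuous induction of $\sigma$. Then $\Pi^{\rm an}$ has a universal completion if and only if $\dim\sigma<\infty$.*

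(ii) *Let $p\ge5$ and let $D$ be the quaternion division algebra over $\mathbf Q_p$. For suitable $L$, the group $\mathrm{GL}_2(D)$ has a topologically irreducible admissible unitary representation $\Pi$, with central and infinitesimal characters, such that $\Pi^{\rm an}$ has no universal completion.*

### 0.3. Mahler bases

In this paragraph $G$ is any $p$-adic Lie group, and $\Pi$ is admissible but not necessarily unitary.

**Theorem 0.5.** *There are an orthonormal basis $(e_\mu)$ of $\Pi$, integers $|\mu|\ge0$ taking each value finitely often, and $r_0>0$, such that*
$$v^{(r)}\Big(\sum x_\mu e_\mu\Big)=\inf_\mu\big(v_p(x_\mu)-r|\mu|\big)\qquad\text{for all }r\le r_0 .$$

**Corollary 0.6.** (i) *$\Pi_r$ is dense in $\Pi^{\rm an}$ for $r\le r_0$.*

(ii) *If $\Pi'$ is also admissible, every continuous $\mathfrak g$-equivariant map $\Pi^{\rm an}\to\Pi'^{\rm an}$ is equivariant for an open subgroup of $G$.*

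This answers the question posed in the introduction of [CD], without the finite length hypothesis made there. The closest earlier result is due to Sorgdrager [So, Prop. 5.1, Cor. 5.2]. Extending an argument of [ST2], he shows that the graded module of the dual of $\Pi_0$ has no torsion for the symbol of $\varpi$ when $r$ is small, and deduces that $\Pi_r$ is dense in the Banach space $\Pi$.

### 0.4. Singular support and a maximum principle

Each norm on $\mathfrak g$ defines a filtration on $\pi^\vee$ whose graded module is finite over a polynomial ring. We call $\pi$ *rational* if, for every norm, the support of this module is covered by the subspaces orthogonal to finitely many minimal parabolic subalgebras defined over $\mathbf Q_p$ (Definition II.2). Theorem 0.1 is the combination of the next two statements.

**Proposition 0.7.** *Elementary representations are rational. Rationality is preserved by subquotients, extensions and parabolic induction.*

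**Theorem 0.8.** *The conclusions of Theorem 0.1 hold whenever $\pi$ is rational.*

The idea behind Theorem 0.8 is that of Howe and of Moy–Prasad [MP] for smooth representations: a nilpotent leading term allows one to lower the depth by moving in the building. Here the radius of analyticity plays the role of the depth. Each move changes valuations by $O(r)$, and these errors form a convergent geometric series. Graded modules of $\pi^\vee$ are a basic tool in [BHHMS], and [So] relates them to analytic vectors.

## I. Standard bases of Iwasawa modules

This chapter adapts the division algorithm for power series to Iwasawa algebras. The point is that one set of standard monomials computes the quotient valuation for all small radii at once.

### I.1. Weighted filtrations

Let $H$ and $h_1,\dots,h_d$ be as in §0.1. Put $\Lambda=\mathcal O[[H]]$ and $\bar\Lambda=\Lambda/\varpi$. Each element of $\Lambda$ has a unique expansion $\sum c_\alpha b^\alpha$.

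For $u\in\mathbf R_{>0}^d$, let $F_u^s$ be the closed span of the products $\varpi^ab_{i_1}\cdots b_{i_n}$ of weight $a\,v_p(\varpi)+\sum u_{i_j}\ge s$. These are two-sided ideals, and they form a basis of neighbourhoods of $0$. The set of weights is discrete. The binomial formula gives
$$h_1^{a_1}\cdots h_d^{a_d}-1\in F_u^s,\qquad s=\min\big(1,\ \min_l p^{v_p(a_l)}u_l\big).\tag{1}$$

Call $w\in\mathbf R^d_{>0}$ *tame* if, for all $i<j$, the commutator $h_jh_ih_j^{-1}h_i^{-1}=\prod h_l^{a_l}$ satisfies $p^{v_p(a_l)}w_l>w_i+w_j$ for every $l$. Tame weights form an open cone. It contains $(1,\dots,1)$ because $H$ is uniform.

**Lemma I.1.** *If $u$ is tame and $\max u_i<\frac12$, then*
$$F_u^s=\Big\{\sum c_\alpha b^\alpha:\ v_p(c_\alpha)+u\cdot\alpha\ge s\text{ for all }\alpha\Big\}.$$
*Moreover $\mathrm{gr}_u\Lambda=k[\epsilon,B_1,\dots,B_d]$, where $\epsilon$ and $B_i$ are the symbols of $\varpi$ and $b_i$.*

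*Proof.* We have $b_jb_i-b_ib_j=(c-1)h_ih_j$, where $c$ is the commutator above. By (1), the symbols of the $b_i$ commute. So each graded piece is spanned by ordered monomials. By successive approximation, an element of $F_u^s$ is a convergent sum of ordered monomials of weight $\ge s$. Both assertions follow from the uniqueness of expansions. ∎

For tame $w$, the filtration induced on $\bar\Lambda$ by $F_{rw}$ does not depend on $r$ once degrees are divided by $r$. We write it $\bar F^s$. Its graded ring is $A=k[B_1,\dots,B_d]$, with $\deg B_i=w_i$.

For a finite $\Lambda$-module $M$, put $v_u(m)=\sup\{s: m\in F^s_uM\}$.

**Lemma I.2.** *Let $w$ be tame. Let $v'$ be the valuation defined by the group $H^{p^n}$, the generators $h_i^{p^n}$ and the weight $rp^nw$. There is $C$ such that $v'\le v_{rw}\le v'+Cr$ on $M$ for all small $r$.*

*Proof.* For small $r$, the element $h_i^{p^n}-1$ has symbol $B_i^{p^n}$. This gives the first inequality. The monomials $B^\beta$ with all $\beta_i<p^n$ generate $\mathrm{gr}\,\Lambda$ over $k[\epsilon,B_1^{p^n},\dots,B_d^{p^n}]$. Hence $F^s_{rw}=\sum_\beta F'^{\,s-rw\cdot\beta}b^\beta$, which gives the second. ∎

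### I.2. Standard monomials

Let $M$ be a finite $\Lambda$-module without $\varpi$-torsion, with generators $m_1,\dots,m_n$. For a *monomial* $\mu=(\alpha,i)$, put $m_\mu=b^\alpha m_i$. Fix a tame $w$ and a subset $J\subset\{1,\dots,d\}$. Let $w_J$ be obtained from $w$ by setting the coordinates outside $J$ to zero.

**Proposition I.3.** *There is a set $\mathcal B$ of monomials such that each $m\in M$ is uniquely a sum $\sum_{\mu\in\mathcal B}c_\mu m_\mu$ with $c_\mu\in\mathcal O$. There are $r_0,\theta_0>0$ such that, for $u=r(w+\theta w_J)$ with $0<r\le r_0$ and $0\le\theta\le\theta_0$,*
$$v_u(m)=\inf_{\mu=(\alpha,i)\in\mathcal B}\big(v_p(c_\mu)+u\cdot\alpha\big).$$

*Proof.* Write $M=\Lambda^n/R$. Order the monomials first by $w\cdot\alpha$, then by $w_J\cdot\alpha$, then lexicographically. Each nonzero element of $\bar\Lambda^n$ has a least monomial. Let $E$ be the set of least monomials of the nonzero elements of the image of $R$, and let $\mathcal B$ be its complement.

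Since $A$ is commutative, $E$ is stable under translation by $\mathbf N^d$. By Dickson's lemma it is generated by finitely many $\mu_j=(\alpha_j,i_j)$. Choose $f_j\in R$ whose reduction has least monomial $\mu_j$.

For small $r$ and $\theta$, Lemma I.1 applies to $u$. We compare the other terms of $f_j$ with the term $\mu_j$.

- A term with non-unit coefficient has weight at least $v_p(\varpi)$. This exceeds $u\cdot\alpha_j$ for small $r$.
- A term with unit coefficient and the same $w$-weight as $\mu_j$ has $w_J$-weight at least that of $\mu_j$. So its $u$-weight is at least $u\cdot\alpha_j$.
- The remaining terms have $w$-weight at least $w\cdot\alpha_j+\gamma$, for a fixed $\gamma>0$. Their $u$-weight exceeds $u\cdot\alpha_j$ once $\theta\, w_J\cdot\alpha_j<\gamma$.

Thus the $u$-symbol of $f_j$ is a nonzero multiple of $\mu_j$ plus a $k$-linear combination of larger monomials. The graded pieces of $\mathrm{gr}_u\Lambda^n$ are finite-dimensional, so division by these symbols terminates. Hence $\mathrm{gr}_u\Lambda^n$ is the sum of $\mathrm{gr}_uR$ and the $k[\epsilon]$-span of $\mathcal B$. By successive approximation, each $m\in F_u^sM$ has an expansion $\sum_{\mathcal B}c_\mu m_\mu$ in which all terms have weight $\ge s$.

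It remains to prove uniqueness. Suppose that a nonzero series supported on $\mathcal B$ lies in $R$. Since $M$ has no $\varpi$-torsion, we may divide it by a power of $\varpi$ and assume that its reduction is nonzero. Its least monomial then lies in both $E$ and $\mathcal B$, which is absurd. ∎

We record three consequences for these weights.

- One has $v_u(\varpi m)=v_u(m)+v_p(\varpi)$, so $v_u$ extends to $M[1/p]$.
- The symbols of the $m_\mu$, $\mu\in\mathcal B$, form a $k[\epsilon]$-basis of $\mathrm{gr}_{rw}M$.
- Their images form a $k$-basis of $\mathrm{gr}(M/\varpi)=\mathrm{gr}_{rw}M/\epsilon$.

### I.3. Mahler bases and density

*Proof of Theorem 0.5.* The module $M=\mathrm{Hom}_{\mathcal O}(\Pi_0,\mathcal O)$ is finite over $\Lambda$, and $\Pi_0$ is its continuous dual [ST1]. Apply Proposition I.3 with $w=(1,\dots,1)$, and write $v_r=v_{rw}$. We obtain a topological isomorphism $M\simeq\mathcal O^{\mathcal B}$, hence an orthonormal basis $(e_\mu)$ of $\Pi$ dual to $(m_\mu)$. Put $|\mu|=|\alpha|$.

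By Lemma I.1, $v^{(r)}(x)\ge c$ if and only if $v_\Pi(\lambda x)\ge s+c$ for all $s$ and all $\lambda\in F^s_{rw}$. The ideals $F^s_{rw}$ are stable under the anti-involution $h\mapsto h^{-1}$. Therefore
$$v^{(r)}(x)\ge c\iff v_p(m(x))\ge v_r(m)+c\quad\text{for all }m\in M.\tag{2}$$
By Proposition I.3, the right side says that $v_p(x_\mu)\ge r|\mu|+c$ for all $\mu$. ∎

*Proof of Corollary 0.6.* (i) Every $e_\mu$ lies in $\Pi_{r_0}$, and the expansion of $x\in\Pi_r$ converges in $\Pi_{r'}$ for $r'<r\le r_0$.

(ii) By Grothendieck's factorisation theorem, the given map $f$ sends $\Pi_{r_0}$ continuously into some $\Pi'_r$. An element of $F^s_{rw}$ raises $v^{(r)}$ by at least $s$. So for $h$ in a small open subgroup, $h-1$ raises the valuations of both Banach spaces by more than $1$. On both spaces we then have $h=\exp(\log h)$, and the operator $\log h$ is the action of an element of $\mathfrak g$. Hence $fh=hf$ on $\Pi_{r_0}$, and on $\Pi^{\rm an}$ by (i). ∎

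## II. Singular support

We now attach a filtration to each norm on $\mathfrak g$, and prove Proposition 0.7.

### II.1. Norms and charts

Let $G$ be a $p$-adic Lie group. Norms $\nu$ on $\mathfrak g$ are ultrametric and written additively, so that $\nu(pX)=\nu(X)+1$. Every flag of subspaces has an adapted $\nu$-orthogonal basis.

A *chart* for $\nu$ is an orthogonal basis $X_1,\dots,X_d$ with two properties. First, its $\mathbf Z_p$-span $\mathfrak h$ exponentiates to a uniform open subgroup $H$, with minimal generators $h_i=\exp X_i$. Second, for $X,Y\in\mathfrak h$, the elements
$$\log(e^Xe^Y)-X-Y\qquad\text{and}\qquad\log(e^Xe^Ye^{-X}e^{-Y})$$
have $\nu\ge\max(\nu(X),\nu(Y))+2$. By the Campbell–Hausdorff formula, any orthogonal basis becomes a chart after multiplication by a large power of $p$.

The *weight* of a chart is $w=(p^{\nu(X_i)})_i$. For $h=\prod h_l^{a_l}$, the second property gives
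$$p^{\nu(\log h)}=\min_l\, p^{v_p(a_l)}w_l .\tag{3}$$
In particular $w$ is tame. It also shows that, for nonzero $X=\sum a_lX_l\in\mathfrak h$, the symbol of $e^X-1$ in $A$ is
$$\sum_{l:\ \nu(a_lX_l)=\nu(X)}\overline{a_lp^{-v_p(a_l)}}\;B_l^{\,p^{v_p(a_l)}}.\tag{4}$$

Let $M=\mathrm{Hom}_{\mathcal O}(\Pi_0,\mathcal O)$, with $\Pi$ admissible and unitary. Write $v_{\nu,r}=v_{rw}$ for some chart of $\nu$. Below, $O(r)$ denotes a quantity bounded by $Cr$ for all small $r$, with $C$ independent of $m\in M$.

**Lemma II.1.** *If $\nu\le\nu'$, then $v_{\nu,r}\le v_{\nu',r}+O(r)$, whatever the charts.*

*Proof.* By Lemma I.2 we may assume that the group $H$ of the first chart lies in that of the second. By (1) and (3), for small $r$, each $b_i$ has weight at least $rp^{\nu'(X_i)}\ge rw_i$ in the second filtration. So the first filtration is contained in the second. ∎

Thus $v_{\nu,r}$ is well defined up to $O(r)$. Put $g\nu=\nu\circ\mathrm{Ad}(g)^{-1}$. Since $G$ preserves $M$, we have
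$$v_{\nu+\delta,r}=v_{\nu,p^\delta r}+O(r),\qquad v_{g\nu,r}(gm)=v_{\nu,r}(m)+O(r).\tag{5}$$

For a large integer $n$, put $H_{\nu,n}=\exp\{\nu\ge n\}$. Every orthogonal basis with $n\le\nu(X_i)<n+1$ is a chart with this group. We call such charts *normalised*. By (1) and (3), they all define the same filtration on $\bar\Lambda$, and the same filtration on $\Lambda$ for small $r$.

### II.2. Rational representations

Take $H=H_{\nu,n}$. For a subspace $\mathfrak p\subset\mathfrak g$, let $I_{\mathfrak p}\subset A$ be the ideal generated by the symbols of the $e^X-1$ with $X\in\mathfrak p\cap\mathfrak h$. If a normalised chart contains a basis of $\mathfrak p$, then by (4) the corresponding $B_i$ generate $I_{\mathfrak p}$.

**Definition II.2.** A finite $\bar\Lambda$-module $N$ is *carried by $\mathfrak p_1,\dots,\mathfrak p_l$ at $\nu$* if a power of $I_{\mathfrak p_1}\cdots I_{\mathfrak p_l}$ kills $\mathrm{gr}\,N$. An admissible smooth representation $\pi$ of a reductive group is *rational* if, for every norm $\nu$, the dual $\pi^\vee$ is carried at $\nu$ by the Lie algebras of finitely many minimal parabolic subgroups.

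**Lemma II.3.** *Being carried by $\mathfrak p_1,\dots,\mathfrak p_l$ does not depend on $n$ or on the coefficient field, and passes to subquotients. An extension is carried by the union of the families carrying its two terms.*

*Proof.* Call a filtration on $N$ *good* if it has the form $\sum_i\bar F^{\,t-t_i}n_i$, for finitely many generators $n_i$ and real numbers $t_i$. Two good filtrations differ by a bounded shift. By completeness and noetherianity of $A$, a good filtration induces a good filtration on any submodule.

Let $a\in\bar F^s$, and suppose that its symbol is nilpotent on $\mathrm{gr}\,N$ for one good filtration. There is $\gamma>0$ with $[\bar F^s,\bar F^t]\subset\bar F^{s+t+\gamma}$ for all $s,t$, because this holds for the $b_i$. Applying a power of $a$ to the generators, we find $j$ and $\gamma'>0$ such that $a^j$ raises the filtration by at least $js+\gamma'$. Then $a^{jl}$ raises it by $jls+l\gamma'$. For large $l$ the gain $l\gamma'$ absorbs any bounded shift. So the symbol of $a$ is nilpotent for every good filtration.

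The assertions on subquotients and extensions now follow from the exact sequence of graded modules. When $n$ is replaced by $n+1$, a good filtration stays good, as in Lemma I.2. The ring $A$ is replaced by $k[B_1^p,\dots,B_d^p]$, and the generators of $I_{\mathfrak p}$ by their $p$-th powers. So the condition is unchanged. Finally, $\mathrm{gr}$ commutes with extension of $k$. ∎

### II.3. Parabolic induction

**Proposition II.4.** *Let $Q$ be a parabolic subgroup of $G$ with unipotent radical $U$. If $\sigma$ is a rational representation of $Q/U$, then $\mathrm{Ind}_Q^G\sigma$ is rational.*

*Proof.* Fix $\nu$ and $H=H_{\nu,n}$. By Mackey's formula, the dual of the induction is a finite sum of modules
$$N=\bar\Lambda\otimes_{k[[H\cap Q]]}\sigma^\vee,$$
with $(Q,\sigma)$ replaced by conjugates. It suffices to treat one of them.

Choose a normalised chart containing bases of $\mathfrak u\subset\mathfrak q$. Since $Q$ is algebraic, $H\cap Q=\exp(\mathfrak h\cap\mathfrak q)$. The graded ring of $k[[H\cap Q]]$ is the subring $A_Q\subset A$ generated by the variables of $\mathfrak q$.

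After shrinking, $H\cap Q$ maps onto the group of a normalised chart for the quotient norm on $\mathfrak q/\mathfrak u$. On graded rings this map kills the variables of $\mathfrak u$. By hypothesis and Lemma II.3, there are minimal parabolic subgroups $P_j\subset Q$ such that a power of the product of the ideals $I_{\mathfrak p_j}\subset A_Q$ kills $\mathrm{gr}\,\sigma^\vee$. The image of $\mathrm{gr}\,\sigma^\vee$ generates $\mathrm{gr}\,N$ over $A$. So $N$ is carried by the $\mathfrak p_j$. ∎

### II.4. Elementary representations

Let $K=\mathrm{GL}_2(\mathbf Z_p)$, let $I$ be its upper pro-$p$ Iwahori subgroup, and let $N_0\subset I$ be the upper unipotent subgroup. Write $k[[N_0]]=k[[T]]$, and put $t=\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$. The subspaces in the next lemma are familiar from [Pa1] and [Em2].

**Lemma II.5.** *An absolutely irreducible supersingular representation $\tau$ of $\mathrm{GL}_2(\mathbf Q_p)$ has $I$-stable subspaces $V_0,V_1$ with the following properties.*

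(i) *For each $m\ge0$, $\tau$ is a finite sum of subspaces $gV_i$ with $g\in Kt^m$.*

(ii) *$V_i^\vee$ is a cyclic $k[[T]]$-module. The group $I$ preserves its $T$-adic filtration and acts trivially on the graded pieces.*

*Proof.* Put $s=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ and $\omega=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By [Br], there is a nonzero $x_0\in\tau^I$ such that $x_0$ and $x_1=sx_0$ each generate an irreducible representation of $K$. That representation equals $k[N_0]\omega x_i$. Since $ts=p\omega$ and $s^2=p$, it also equals $k[N_0]tx_{i+1}$, with indices modulo $2$.

It follows that
$$V_i=\bigcup_{j\ge0}k[N_0]\,t^jx_{i+j}$$
is an increasing union. It is stable under $I$ because $It^j\subset N_0t^jI$. Moreover $V_i$ is the sum of the $p^m$ subspaces $ut^mV_{i+m}$, for $u\in N_0/N_0^{p^m}$. The space $V_0+V_1$ contains $t^jKx_0$ for all $j\ge0$. By the Cartan decomposition, its finitely many $K$-translates span $\tau$. This proves (i).

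As an increasing union of cyclic torsion $k[[T]]$-modules, $V_i$ has one-dimensional $T$-torsion, and so does each nonzero quotient $V_i/V_i[T^j]$. If $V_i[T^j]$ is $I$-stable, this quotient has a nonzero $I$-fixed vector, which must span its $T$-torsion. Induction on $j$ and duality give (ii). ∎

**Proposition II.6.** *Elementary representations are rational.*

*Proof.* Rationality depends only on the restriction to an open subgroup. By Lemma II.3 we may assume that $\sigma=\tau_1\boxtimes\dots\boxtimes\tau_a\boxtimes1$. The case $a=0$ is clear, so let $a\ge1$.

Let $E_1,\dots,E_a$ be the standard upper nilpotent elements of the factors $\mathfrak{sl}_2$. Let $\mathfrak b$ be the sum of $\mathfrak l$ and the lower Borel subalgebras. Every conjugate of $\mathfrak b$ under $\mathrm{GL}_2(\mathbf Q_p)^a$ contains a minimal parabolic subalgebra.

Fix $\nu$, and let $m$ be a large integer. By Lemma II.5, $\sigma$ is a finite sum of spaces $gV$, where $g\in(Kt^m)^a$ and $V$ is a tensor product of spaces $V_i$. So $\sigma^\vee$ embeds in the direct sum of the $(gV)^\vee$, equivariantly for an open subgroup. It suffices to show that $V^\vee$ is carried by $\mathfrak b$ at $\nu_g=\nu\circ\mathrm{Ad}(g)$.

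Fix a small lattice $\mathfrak j\subset\mathfrak g'$. The map $\mathrm{Ad}(t^m)$ multiplies the upper nilpotent element by $p^m$ and the lower one by $p^{-m}$, and $K$ is compact. So there is an integer $c\ge0$, independent of $m$ and $g$, such that
$$\nu_g(E_l)\ge m-c,\qquad\{Y\in\mathfrak b:\ \nu_g(Y)\ge n\}\subset p^{n-c}\mathfrak j\quad\text{for all }n.$$
Choose $m$ with $p^{m-2c}\ge a+p$. Then choose $n$ large and a normalised chart for $\nu_g$ containing a basis of $\mathfrak b$.

Let $Y$ be a vector of this basis of $\mathfrak b$. Then $e^Y-1=(y-1)^{p^{n-c}}$ with $y\in\exp\mathfrak j$. Lemma II.5 (ii) gives
$$(e^Y-1)V^\vee\subset(T_1,\dots,T_a)^{p^{n-c}}V^\vee .$$
Put $q=p^{n-m+c}$. Since $\nu_g(qE_l)\ge n$, the element $T_l^q=e^{qE_l}-1$ lies in $\bar F^{p^n}$. A monomial of degree $p^{n-c}$ in the $T_l$ is divisible by a product of at least $p^{m-2c}-a\ge p$ of the elements $T_l^q$. Hence
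$$(e^Y-1)V^\vee\subset\bar F^{p^{n+1}}V^\vee .$$
The symbol of $e^Y-1$ has degree less than $p^{n+1}$. It therefore kills the degree zero part of $\mathrm{gr}\,V^\vee$, which generates. So $I_{\mathfrak b}$ kills $\mathrm{gr}\,V^\vee$. ∎

This completes the proof of Proposition 0.7.

## III. The universal completion of $\Pi^{\rm an}$

In this chapter $G$ is reductive, $\Pi$ is admissible and unitary, $\pi$ is rational, and $M=\mathrm{Hom}_{\mathcal O}(\Pi_0,\mathcal O)$. Thus $M/\varpi=\pi^\vee$.

### III.1. One step in the building

Let $\mathcal X$ be the reduced building of $G$. The group $G$ acts cocompactly on it, and any two points lie in a common apartment. Given $x\in\mathcal X$ and a minimal parabolic subgroup $P$, there is a maximal split torus $S\subset P$ whose apartment contains $x$.

The Moy–Prasad filtrations ([MP], [KP, Ch. 13]) give norms $\nu_x$ on $\mathfrak g$, for $x\in\mathcal X$, with two properties:

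- $\nu_{gx}=g\nu_x$ for $g\in G$;
- if $x$ lies in the apartment of $S$, the weight spaces $\mathfrak g_\beta$ of $S$ are orthogonal for $\nu_x$, and $\nu_{x+\eta}=\nu_x+\beta(\eta)$ on $\mathfrak g_\beta$ for $\eta\in X_*(S)\otimes\mathbf R$.

We write $v_{x,r}$ for $v_{\nu_x,r}$.

**Proposition III.1.** *For each $x\in\mathcal X$ there are $y_1,\dots,y_l\in\mathcal X$ and $\delta>0$ such that*
$$\min_j\,v_{y_j,\,p^{2\delta}r}(m)\le v_{x,r}(m)+O(r)\qquad(m\in M).$$

*Proof.* Let $P_1,\dots,P_l$ be minimal parabolic subgroups whose Lie algebras carry $\pi^\vee$ at $\nu_x$. Work with $H_{\nu_x,n}$ for $n$ large. Put $I_j=I_{\mathfrak p_j}$ and $N=\mathrm{gr}\,\pi^\vee$. A power of $\prod I_j$ kills $N$. By repeated use of the Artin–Rees lemma, there is $\kappa$ with
$$\bigcap_jI_j^\kappa N=0.$$

For each $j$, choose a maximal split torus $S_j\subset P_j$ whose apartment contains $x$. Choose a normalised chart consisting of $S_j$-weight vectors. Let $w^j$ be its weight and $J_j$ the set of indices of its vectors lying in $\mathfrak p_j$. Proposition I.3 gives a set of monomials $\mathcal B_j$.

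Fix $\theta>0$ small enough for all $j$. Let $\nu^j$ be the norm with the same orthogonal basis, whose values on the basis vectors in $\mathfrak p_j$ are increased by $\log_p(1+\theta)$. As $n$ is large, the basis is also a chart for $\nu^j$. Its weight is $w^j+\theta w^j_{J_j}$.

Let $m\ne0$. The filtration defined by $\nu_x$ and $r$ is the same for all $j$. Write the symbol of $m$ as $\epsilon^az$, where $z$ has nonzero image $\bar z$ in $N$. Choose $j$ with $\bar z\notin I_j^\kappa N$. Then the expansion of $\bar z$ in the basis $\mathcal B_j$ involves a monomial $\mu=(\alpha,i)$ whose degree in the variables of $J_j$ is less than $\kappa$.

The coefficient $c_\mu$ of $m$ satisfies $v_p(c_\mu)+rw^j\cdot\alpha=v_{x,r}(m)$. Proposition I.3 therefore gives
$$v_{\nu^j,r}(m)\le v_{x,r}(m)+r\theta\kappa p^{n+1}.\tag{6}$$

Now choose $\eta_j\in X_*(S_j)\otimes\mathbf R$ such that $\beta(\eta_j)<0$ for all weights $\beta$ of $\mathfrak g/\mathfrak p_j$. Take it small enough that $\beta(\eta_j)<\log_p(1+\theta)$ for all weights of $\mathfrak g$. Put $y_j=x+\eta_j$. For small $\delta>0$ we have $\nu_{y_j}+2\delta\le\nu^j$ for all $j$. The result follows from (6), (5) and Lemma II.1. ∎

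### III.2. Iteration

Recall the valuations $v_r$ of §I.3.

**Proposition III.2.** *For every sufficiently small $r_0>0$ there is $C$ with the following property. For each $r\le r_0$ there is a finite set $\Sigma\subset G$ such that*
$$\min_{g\in\Sigma}v_{r_0}(gm)\le v_r(m)+C\qquad(m\in M[1/p]).$$

*Proof.* For $x\in\mathcal X$, let $\delta(x)$ be given by Proposition III.1. Let $U_x$ be an open neighbourhood of $x$ on which $\nu_y\ge\nu_x-\delta(x)$. By cocompactness there is a finite set $E\subset\mathcal X$ such that the $G$-translates of the $U_x$, $x\in E$, cover $\mathcal X$. Fix a chart for each $x\in E$, and put
$$\delta=\min_{x\in E}\delta(x),\qquad\phi_r(m)=\min_{x\in E}v_{x,\,p^{-\delta(x)}r}(m).$$

Let $x\in E$. Proposition III.1, applied at the parameter $p^{-\delta(x)}r$, gives
$$\min_jv_{y_j,\,p^{\delta}r}(m)\le v_{x,\,p^{-\delta(x)}r}(m)+O(r).$$
Choose $g_j\in G$ and $x_j\in E$ with $g_jy_j\in U_{x_j}$. By (5) and Lemma II.1,
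$$\phi_{p^\delta r}(g_jm)\le v_{y_j,\,p^\delta r}(m)+O(r).$$
Only finitely many points and group elements have been used. So there are a finite set $\Sigma_1\subset G$ and a constant $C_1$ such that, for all small $r$ and all $m\in M$,
$$\min_{g\in\Sigma_1}\phi_{p^\delta r}(gm)\le\phi_r(m)+C_1r .$$

Fix a small $r_1$ and apply this inequality $n$ times. The errors form a geometric series, so
$$\min_{g\in\Sigma_1^n}\phi_{r_1}(gm)\le\phi_{p^{-n\delta}r_1}(m)+\frac{C_1r_1}{p^\delta-1}.$$
By Lemmas I.2 and II.1, there is $c\ge1$ with $v_{r/c}-O(r)\le\phi_r\le v_{cr}+O(r)$. Take $r_1=cr_0$, and take $n$ with $cp^{-n\delta}r_1\le r$. This proves the inequality on $M$, with $C$ independent of $r$. It extends to $M[1/p]$ by homogeneity. ∎

### III.3. End of the proofs

*Proof of Theorem 0.8.* (i) Take $r_0$ and an integer $C$ as in Proposition III.2, and put $\mathcal L=\sum_gg\Pi^0_{r_0}$. Clearly $\mathcal L\subset\Pi_0\cap\Pi^{\rm an}$.

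Let $x\in\Pi_r^0$ with $r\le r_0$. By (2) and Proposition III.2,
$$v_p(m(x))\ge\min_{g\in\Sigma}v_{r_0}(gm)-C\qquad(m\in M[1/p]).$$
Embed $M[1/p]$ in $M[1/p]^\Sigma$ by $m\mapsto(gm)_g$. The Hahn–Banach theorem, valid because $L$ is spherically complete, gives linear forms $x_g$ on $M[1/p]$ such that
$$m(x)=\sum_gx_g(gm),\qquad v_p(x_g(m))\ge v_{r_0}(m)-C.$$
Each $x_g$ is continuous on the compact module $M$, so it is an element of $\Pi$. By (2) it lies in $p^{-C}\Pi^0_{r_0}$. Thus $x=\sum g^{-1}x_g$ lies in $p^{-C}\mathcal L$.

By Theorem 0.5, every element of $\varpi(\Pi_0\cap\Pi^{\rm an})$ lies in $\Pi_r^0$ for $r$ small enough. As $C$ does not depend on $r$, we obtain
$$\varpi p^C(\Pi_0\cap\Pi^{\rm an})\subset\mathcal L\subset\Pi_0\cap\Pi^{\rm an}.$$

(ii) A continuous $G$-map from $\Pi^{\rm an}$ to a unitary Banach representation is bounded on $\Pi^0_{r_0}$. It is then bounded on $\mathcal L$, and so on $\Pi_0\cap\Pi^{\rm an}$. Since $\Pi^{\rm an}$ is dense in $\Pi$, the map extends uniquely.

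(iii) The closure $\Theta$ of $\mathcal L$ is an open bounded $G$-stable lattice in $\Pi$. By Theorem 0.5, the image of $\Pi_{r_0}^0$ in $\Theta/\varpi$ is finite-dimensional, and it generates $\Theta/\varpi$. As $\Theta/\varpi$ is admissible, its endomorphism ring is finite-dimensional. That ring contains $\mathrm{End}_G(\Theta)/\varpi$, so $\mathrm{End}_G(\Pi)$ is finite-dimensional over $L$.

The algebra $Z(\mathfrak g)$ acts on $\Pi^{\rm an}$ by continuous $G$-maps. By (ii), it acts through $\mathrm{End}_G(\Pi)$. If $\Pi$ is absolutely irreducible, this ring is $L$ by [DS]. ∎

Theorem 0.1 follows from Theorem 0.8 and Proposition 0.7.

*Proof of Corollary 0.2.* We may enlarge $k$. First let $G'$ be split of semisimple rank one, and let $\sigma$ be an absolutely irreducible admissible representation of $G'$. It has a central character, and its restriction to $\mathrm{SL}_2(\mathbf Q_p)$ has finite length.

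Extend a constituent of this restriction to $\mathbf Q_p^\times\mathrm{SL}_2(\mathbf Q_p)$, and induce to $\mathrm{GL}_2(\mathbf Q_p)$. This shows that it occurs in the restriction of an irreducible admissible representation of $\mathrm{GL}_2(\mathbf Q_p)$. By [BL] and [Br], that representation is supersingular or a subquotient of a principal series. On a small open subgroup, every principal series is isomorphic to the induction of the trivial character. So $\sigma$ is rational, by Lemma II.3 and Propositions II.4 and II.6.

In rank two, a non-supercuspidal constituent is a subquotient of the induction of such a $\sigma$, or of a character. In both cases $\pi$ is rational, and Theorem 0.8 applies. ∎

## IV. Induction from a minimal parabolic subgroup

We prove Theorem 0.4. Let $P=G'U$ be a minimal parabolic subgroup, so that $G'$ is compact modulo its centre. Let $\Pi$ be the space of continuous maps $f:G\to\sigma$ with $f(bg)=bf(g)$ for $b\in P$, on which $G$ acts by right translation. It is admissible and unitary.

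### IV.1. Existence of a universal completion

If $\dim\sigma<\infty$, Theorem 0.1 applies. Suppose that $\sigma$ is infinite-dimensional and that $\Pi^{\rm an}$ has a universal completion. Let $\mathcal L\subset\Pi^{\rm an}$ be the preimage of its unit ball. Then $\mathcal L$ is open, and every continuous $G$-invariant seminorm is bounded on it.

Let $\lambda$ be any continuous linear form on $\sigma^{\rm an}$. The space $P\backslash G$ is compact, $U$ acts trivially on $\sigma$, and the centre of $G'$ acts by a unitary character. So the forms $f\mapsto\lambda(f(g))$, $g\in G$, are unit multiples of the translates of one form by a compact subset of $G$. They are therefore equicontinuous on $\Pi^{\rm an}$. Thus $f\mapsto\sup_g|\lambda(f(g))|$ is a continuous $G$-invariant seminorm, and it is bounded on $\mathcal L$.

Let $\bar U_0$ be a compact open subgroup of the opposite unipotent radical. For $x\in\sigma^{\rm an}$, let $s(x)$ be the function supported on $P\bar U_0$ with $s(x)(b\bar u)=bx$. This function is locally analytic, and $s:\sigma^{\rm an}\to\Pi^{\rm an}$ is continuous. We conclude that every $\lambda$ is bounded on the open lattice $\mathcal L'=s^{-1}(\mathcal L)$.

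Take a basis $(e_\mu)$ of $\sigma$ as in Theorem 0.5. Let $c_\mu\ge0$ be the least integer with $p^{c_\mu}e_\mu\in\mathcal L'$. As $\mathcal L'$ is open, $c_\mu\le r|\mu|+O(1)$ for every small $r$. So the formula
$$\lambda(e_\mu)=p^{-c_\mu-\lfloor\sqrt{|\mu|}\rfloor}$$
defines a continuous linear form on $\sigma^{\rm an}$. It is unbounded on $\mathcal L'$, because the $|\mu|$ are unbounded. This contradiction proves (i). ∎

### IV.2. The group $\mathrm{GL}_2(D)$

Let $\rho$ be an absolutely irreducible two-dimensional representation of $\mathrm{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ with two properties:

- its Sen weights do not differ by an integer;
- its semisimplified reduction is $\chi_1\oplus\chi_2$, where $\chi_1\chi_2^{-1}$ is neither trivial, nor the mod $p$ cyclotomic character, nor its inverse.

A suitable induction from the unramified quadratic extension will do.

Apply Scholze's functor [Sc] to the Banach representation of $\mathrm{GL}_2(\mathbf Q_p)$ attached to $\rho$. The result is an admissible unitary representation of $D^\times$. It is nonzero by [Pa2, Th. 1.1]. By [DPS, Th. 1.1 and 1.2], it has finite length and the same infinitesimal character as the original representation. By the condition on the Sen weights, this is not the infinitesimal character of a finite-dimensional representation.

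After enlarging $L$, let $\tau$ be an absolutely irreducible subquotient. It is infinite-dimensional and has central and infinitesimal characters. It has no nonzero vector fixed by the norm one subgroup $D^1$.

Take $G=\mathrm{GL}_2(D)$ and $\sigma=\tau\boxtimes1$. Then $\Pi$ has a central character, and $\Pi^{\rm an}$ has no universal completion by (i).

For $z\in Z(\mathfrak g)$, write $z\in\gamma(z)+\mathfrak u\,U(\mathfrak g)$ with $\gamma(z)\in Z(\mathfrak g')$. Then $(zf)(1)=\gamma(z)f(1)$, and $\gamma(z)$ acts on $\sigma^{\rm an}$ by a scalar. Applying this to the translates of $f$ shows that $\Pi^{\rm an}$ has an infinitesimal character.

It remains to prove irreducibility, for which we adapt the usual argument for principal series modulo $p$. Let $\omega$ be the nontrivial Weyl element. The map $f\mapsto(u\mapsto f(\omega u))$ identifies $\Pi'=\{f:f(1)=0\}$ with the space of continuous maps $U\to\sigma$ vanishing at infinity. The group $U$ acts by translations, and the centre of $G'$ acts by dilations, up to unit scalars.

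Let $W\ne0$ be a closed $G$-stable subspace. Suppose that $W\cap\Pi'=0$. Since $uf-f\in\Pi'$ for $u\in U$, the group $U$ acts trivially on $W$, and hence so does $\mathrm{SL}_2(D)$. Then $f(1)$ is fixed by $D^1$ for all $f\in W$. This forces $W=0$. So $W'=W\cap\Pi'$ is nonzero.

Fix a compact open subgroup $U_0\subset U$ and an integer $a\ge1$. Let $V$ be the image of the unit ball of $W'$ in $C_c^\infty(U,\sigma_0/\varpi^a)$, and put
$$\sigma'=\{y\in\sigma_0/\varpi^a:\ 1_{U_0}\,y\in V\}.$$
Translations and dilations give $C^\infty_c(U,\sigma')\subset V$.

We claim that equality holds. A nonzero element of $V/C_c^\infty(U,\sigma')$ is supported in a dilate $U_1$ of $U_0$. Since $U_1$ is a pro-$p$ group, the module that this element generates contains a nonzero $U_1$-fixed function $1_{U_1}y$. Dilating shows that $y\in\sigma'$, so this function is zero, a contradiction.

Since $a$ is arbitrary and $W'$ is closed, $W'$ contains $C_c^\infty(U,L)\,x$ whenever $x$ is a value of an element of $W'$. The vectors $x$ with this property form a nonzero closed $G'$-stable subspace of $\sigma$, hence all of $\sigma$. So $W$ contains $\Pi'$, and therefore $\Pi'+\omega\Pi'=\Pi$. This proves (ii). ∎
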